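\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate[1]{label=(\roman*),leftmargin=*}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\oO}{\mathrm{O}}
\newcommand{\oG}{\mathrm{G}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\EC}{\mathrm{EC}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\rK}{\widetilde{K}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfC}{\mathbf{C}}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{nconvention}{Convention}
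\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{Morlet's delooping is optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classifying space of the diffeomorphism group of the $d$-disc is an $E_d$-algebra. We show that for $d\ge6$ this structure does not extend to an $E_{d+1}$-structure, and that the underlying space admits no infinite loop space structure at all. In addition, we prove that no connective cover of $\Top(d)/\oO(d)$ is an $H$-space for $d\ge6$, and that the $E_{m+1}$-structure on the space of framed long $m$-knots does not extend if $m\ge6$ or if the codimension is at least three. The main ingredient is a lower bound on the rank of vector bundles over products of Moore spaces.
\end{abstract}

\maketitle

The group $\Diff_\partial(D^d)$ of diffeomorphisms of the closed $d$-disc fixing the boundary governs the difference between smooth and topological families of $d$-manifolds for $d\ne4$. Diffeomorphisms supported in disjoint subdiscs commute, so its classifying space is an algebra over the operad $E_d$ of little $d$-discs, and hence a $d$-fold loop space. Morlet's theorem \cite{BL,KS} provides a $d$-fold delooping in terms of the group $\Top(d)$ of homeomorphisms of $\bfR^d$:
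\[
\BDiff_\partial(D^d)\simeq\Omega^d_0\big(\Top(d)/\oO(d)\big)\quad\text{for }d\neq4.
\]
This raises the question of whether one can deloop further. For $d\le3$ one can, since the group is contractible \cite{Smale,Hatcher}. In high dimensions, many of the spaces used to study $\BDiff_\partial(D^d)$ are \emph{infinite} loop spaces: its block analogue $\Omega_0^d(\Top/\oO)$, Weiss and Williams' model for the difference between the two in the concordance stable range \cite{WW}, and Krannich and Kupers' $\mathcal{D}\mathrm{isc}$-structure space, which measures the error of embedding calculus \cite{KK}. Rationally, the underlying space is an infinite loop space as well, as is any connected $H$-space. Our main result is that the answer is nevertheless negative in every dimension $d\ge6$.

\begin{bigthm}\label{thm:A}
Fix $d\ge6$.
\begin{enumerate}
\item The $E_d$-structure on $\BDiff_\partial(D^d)$ does not extend to an $E_{d+1}$-structure.
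\item There is an integer $N$ such that the space $\BDiff_\partial(D^d)$ is not equivalent to any $N$-fold loop space. In particular, it is not an infinite loop space. The same holds for each connective cover of each of its iterated loop spaces, with $N$ depending on the space.
\end{enumerate}
\end{bigthm}

\subsection*{Adding smoothings}
Whitney sum makes $\Top/\oO$ and $\PL/\oO$ into infinite loop spaces, which is why concordance classes of smooth structures on a high-dimensional smooth manifold form an abelian group. We show that there is no unstable counterpart of this addition, even if one discards any finite number of homotopy groups.

\begin{bigthm}\label{thm:B}
Fix $d\ge6$ and let $X$ be $\Top(d)/\oO(d)$ or $\PL(d)/\oO(d)$.
\begin{enumerate}
\item Neither $X$ nor any of its connective covers is an $H$-space.
\item The Postnikov truncation $\tau_{\le n}X$ is not an $H$-space for $n\ge2d+7$.
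\end{enumerate}
\end{bigthm}

For comparison, $\Top(d)/\oO(d)\to\Top/\oO$ is $(d+2)$-connected \cite[Essay V, \S5]{KS}, so the truncation $\tau_{\le d+1}(\Top(d)/\oO(d))$ is an infinite loop space.

\subsection*{Long knots}
For $m\ge1$ and $c\ge0$, let $\EC(m,c)$ be the topological monoid of smooth self-embeddings of $\bfR^m\times D^c$ that are the identity outside $D^m\times D^c$. This is Budney's model for the space of framed long $m$-knots of codimension $c$ \cite{Budney}, and $\EC(d,0)\simeq\Diff_\partial(D^d)$. Juxtaposition and composition make it an $E_{m+1}$-algebra (see Section \ref{sec:derivative}). The first part of Theorem \ref{thm:A} is the case $c=0$ of the following.

\begin{bigthm}\label{thm:C}
If $m\ge6$ or $c\ge3$, then the $E_{m+1}$-structure on $\EC(m,c)$ does not extend to an $E_{m+2}$-structure.
\end{bigthm}

\subsection*{The method}
Taking derivatives maps the deloopings in question to $\BO(n)$ for a \emph{finite} $n$. An $H$-space structure on such a delooping would combine $r$ maps from a space $P$ to a map from $P^{\times r}$, and thus produce vector bundles of rank $n$ over $P^{\times r}$ for all $r$. We find Moore spaces $P$ of arbitrarily high connectivity for which $K$-theory forces the rank to grow linearly in $r$.

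\begin{nrem}
We comment on earlier work and on the scope of the results.
\begin{enumerate}
\item The bundles we start from are unstable versions of Milnor's nontrivial vector bundles over $S^7\cup_7e^8$ that are trivial as microbundles \cite[Lemma 9.1]{Milnor}. The idea of propagating classes in $\PL(d)/\oO(d)$ by periodic families is due to Burghelea--Lashof \cite[Theorem 7.4]{BL} at odd primes, and to Crowley--Schick \cite{CS} and Crowley--Schick--Steimle \cite{CSS18} at the prime $2$. The last three authors also gave the first example, for $d=11$, in which the derivative map is nontrivial on homotopy groups \cite{CSS23}.
\item Bounding ranks by $\gamma$-operations goes back to Atiyah \cite{AtiyahImm}. Obstructing commutativity by bundles over a product is in the spirit of Bott's calculation of Samelson products \cite{Bott}.
\item For $m=1$, the Browder bracket on the homology of spaces of long knots is known to be nontrivial in many cases \cite{BC,Sakai,Salvatore}, which also obstructs an $E_3$-structure. A relation between the Browder bracket of $\BDiff_\partial(D^d)$ and the bracket in graph homology has been announced by Chen, Koytcheff, and Kupers. Our obstructions are torsion, and we make no claim about rational brackets.
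\item We do not settle the cases $d=4,5$ of Theorem \ref{thm:A}. The integer $N$ in its second part comes from a compactness argument, and we do not know whether one can take $N=d+1$ for $\BDiff_\partial(D^d)$.
\end{enumerate}
\end{nrem}

\tableofcontents

\section{Homotopical preparations}
This section collects the facts on Moore spaces, $K$-theory, and iterated loop spaces that enter the proofs.

\begin{nconvention}
Spaces and maps are based, and ``equivalence'' means weak homotopy equivalence. The letter $p$ denotes an odd prime and $\rK$ reduced complex $K$-theory in degree $0$.
\end{nconvention}

\subsection{Moore spaces}\label{sec:moore}
For $l\ge3$ we write $P^l(p)=S^{l-1}\cup_pe^l$. This is a simply connected suspension, and $\Sigma P^l(p)=P^{l+1}(p)$. The group $\rK(P^l(p))$ vanishes for odd $l$. For $l=2b$ it has order $p$ and is generated by the pullback of the Bott class $\beta_b\in\rK(S^{2b})$ along the pinch map. We use two further facts.
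\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} There is an equivalence $P^k(p)\wedge P^l(p)\simeq P^{k+l}(p)\vee P^{k+l-1}(p)$; see \cite[Section 6.2]{Neisendorfer}.
\item\label{M2} For $l\ge3$ there is a map $P^{l+2p-2}(p)\to P^l(p)$ that induces an isomorphism in $K$-theory. This is Cohen and Neisendorfer's desuspension \cite{CN} of the Adams map \cite{Adams}.
\end{enumerate}

\subsection{$\gamma$-operations}
The operations $\gamma^i$ on $K$-theory are the coefficients of the series $\gamma_t=\lambda_{t/(1-t)}$. They satisfy $\gamma_t(x+y)=\gamma_t(x)\gamma_t(y)$, and for a complex vector bundle $V$ of rank $n$ one has \cite{AtiyahImm}
\begin{equation}\label{eq:rank}
\gamma^i([V]-n)=0\quad\text{for }i>n.
\end{equation}

\begin{lem}\label{lem:gamma}
Set $q=(p+1)/2$. For $i\ge1$ and $b\ge2$, define $c_{b,i}\in\bfZ$ by $\gamma^i(\beta_b)=c_{b,i}\beta_b$.
\begin{enumerate}
\item If $i>p$, then $p$ divides $c_{b,i}$.
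\item If $b\equiv q\pmod{p-1}$, then $p$ divides $c_{b,i}$ for $i>q$, but not for $i=q$.
\end{enumerate}
\end{lem}

\begin{proof}
Products in $\rK(S^{2b})$ vanish and $\psi^k(\beta_b)=k^b\beta_b$, so Newton's formula gives $\lambda^k(\beta_b)=(-1)^{k-1}k^{b-1}\beta_b$. Since $\gamma^i=\sum_{k=1}^i\binom{i-1}{k-1}\lambda^k$, we obtain
\[
c_{b,i}=\sum_{k=1}^i(-1)^{k-1}\binom{i-1}{k-1}k^{b-1}.
\]
Up to sign, this is the $(i-1)$st forward difference of the polynomial $x^{b-1}$ at $x=1$. It is thus divisible by $(i-1)!$, which proves (i). In the situation of (ii), we have $k^{b-1}\equiv k^{q-1}\pmod p$ for all integers $k$, so modulo $p$ we may replace $x^{b-1}$ by $x^{q-1}$. The $(i-1)$st difference of the latter is zero for $i>q$ and equals $(q-1)!$ for $i=q$.
\end{proof}

\subsection{Iterated loop spaces}\label{sec:loops}
The functor $\Omega^k$ from based spaces to $E_k$-algebras in spaces has a left adjoint $B^k$, the $k$-fold bar construction. It preserves finite products, and takes values in connected spaces for $k\ge1$. By Dunn additivity, an $E_{k+l}$-algebra is the same as an $E_l$-algebra in $E_k$-algebras; see \cite[5.1.2.2, 5.2.6]{Lurie}. In particular, if the structure of an $E_k$-algebra $A$ extends to an $E_{k+1}$-structure, then $B^kA$ is an $H$-space.

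For the second part of Theorem \ref{thm:A} we also need the following result of McGibbon \cite{McGibbon}, which rests on Miller's proof of the Sullivan conjecture \cite{Miller}.

\begin{thm}[McGibbon]\label{thm:mcgibbon}
If $Q$ is a connected infinite loop space with torsion fundamental group and $F$ is a finite nilpotent complex, then the space of based maps from $Q$ to the $p$-completion $F^\wedge_p$ is weakly contractible.
\end{thm}

\section{Vector bundles over products of Moore spaces}
We now single out a class of vector bundles, and show that their classifying maps cannot factor through spaces with too much multiplicative structure.

\subsection{The rank estimate}
\begin{thm}\label{thm:rank}
Set $q=(p+1)/2$ and $P=P^{2a}(p)$, where $a\ge2$ and $a\equiv q\pmod{p-1}$. If a complex vector bundle $V$ over $P^{\times r}$ is stably nontrivial on each of the $r$ factors, then its rank is at least $qr$.
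\end{thm}

\begin{proof}
Pulling back along the projections to the smash products gives a decomposition
\[
\rK(P^{\times r})=\bigoplus_{\varnothing\neq S\subseteq\{1,\ldots,r\}}K_S\quad\text{with}\quad K_S\cong\rK(P^{\wedge S}).
\]
Each summand is preserved by $\gamma^i$ for $i\ge1$. The reduced diagonal of the suspension $P$ is nullhomotopic, so
\begin{equation}\label{eq:products}
K_S\cdot K_T=0\quad\text{if }S\cap T\neq\varnothing.
\end{equation}
In particular $\gamma^i$ is additive on $K_S$. By \ref{M1}, the space $P^{\wedge S}$ is a wedge of mod $p$ Moore spaces. Hence $K_S$ is annihilated by $p$ and is generated by pullbacks of Bott classes along maps to spheres. Lemma \ref{lem:gamma} now shows the following.
\begin{enumerate}[label=(\alph*)]
\item If $|S|=1$, then $\gamma^i$ vanishes on $K_S$ for $i>q$ and is injective for $i=q$.
\item If $|S|\ge2$, then $\gamma^i$ vanishes on $K_S$ for $i\ge q|S|$, since $q|S|\ge p+1$.
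\end{enumerate}
Let $n$ be the rank of $V$ and write $[V]-n=\sum_Sw_S$ with $w_S\in K_S$. By assumption $w_{\{j\}}\ne0$ for all $j$. Expanding $\gamma_t([V]-n)=\prod_S\gamma_t(w_S)$ and using \eqref{eq:products}, we find that $\gamma^{qr}([V]-n)$ is the sum of the products
\[
\gamma^{i_1}(w_{S_1})\cdots\gamma^{i_k}(w_{S_k})
\]
over collections of pairwise disjoint sets $S_1,\ldots,S_k$ and positive integers $i_1,\ldots,i_k$ with sum $qr$. By (a) and (b), a nonzero term has $i_j\le q|S_j|$ for all $j$, with strict inequality unless $S_j$ is a singleton. As $\sum_j|S_j|\le r$, only one term remains:
\[
\gamma^{qr}([V]-n)=\gamma^q(w_{\{1\}})\cdots\gamma^q(w_{\{r\}}).
\]
By (a), this is an external product of nonzero elements of $\rK(P)$. The external product maps $\rK(P^{\wedge j})\otimes\rK(P)\to\rK(P^{\wedge(j+1)})$ are injective by the K\"unneth theorem \cite{AtiyahKunneth}, and all these groups are vector spaces over $\bfZ/p$. Thus $\gamma^{qr}([V]-n)\neq0$, and \eqref{eq:rank} gives $n\ge qr$.
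\end{proof}

\subsection{Test bundles}
\begin{dfn}
A \emph{test bundle} is a map $\xi\colon P^{2a}(p)\to\BO(n)$, with $a\ge2$ and $a\equiv(p+1)/2\pmod{p-1}$, such that the complexification of the classified vector bundle is stably nontrivial.
\end{dfn}

Adding a trivial summand to a test bundle gives a test bundle, and so does precomposition with the map in \ref{M2}. We call the test bundles obtained from $\xi$ by repeating the latter operation its \emph{iterates}. Their base spaces become arbitrarily highly connected.

\begin{ex}\label{ex:so3}
A generator of $\pi_4(\BO(3))$ has first Pontryagin class $\pm4$, so its complexification represents $\pm4\beta_2$. Its pullback to $P^4(3)$ is therefore a test bundle of rank $3$.
\end{ex}

\begin{cor}\label{cor:hspace}
A test bundle does not factor up to homotopy through a connected $H$-space.
\end{cor}

\begin{proof}
Suppose that $\xi$ factors as $P\to Y\to\BO(n)$ for a connected $H$-space $Y$. We may assume that the base point of $Y$ is the unit. Iterated multiplication then gives for every $r$ a map $P^{\times r}\to Y^{\times r}\to Y\to\BO(n)$ whose restriction to each factor is homotopic to $\xi$. Applied to the complexification, Theorem \ref{thm:rank} yields $n\ge qr$ for all $r$, which is absurd.
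\end{proof}

The next result concerns factorisations that only exist after looping.

\begin{prop}\label{prop:loops}
Let $\xi\colon\Sigma^{k+1}P^l(p)\to\BO(n)$ be a test bundle with $k\ge1$ and $l\ge3$, and let $v\colon P^l(p)\to\Omega^k\SO(n)$ be its adjoint. There is an integer $N$ such that $v$ does not factor up to homotopy through an $N$-fold loop space.
\end{prop}

\begin{proof}
We abbreviate $P=P^l(p)$, $T=\Omega^k\SO(n)$, and $Q=\Omega^\infty\Sigma^\infty P$. If the claim fails, then $v$ extends along $P\to\Omega^N\Sigma^NP$ for every $N$. We first deduce that it extends to $Q$.

Let $S_i\subseteq[Q,\tau_{\le i}T]$ be the set of homotopy classes that restrict on $P$ to the truncation of $v$. The connectivity of $\Omega^N\Sigma^NP\to Q$ tends to infinity with $N$, so $S_i$ is nonempty. The space $Q$ is simply connected with finite homotopy groups, and hence has finite reduced homology groups. As the homotopy groups of $T$ are finitely generated, obstruction theory shows that $S_i$ is finite. It follows that $\lim_iS_i$ is nonempty. The map $[Q,T]\to\lim_i[Q,\tau_{\le i}T]$ is surjective, so there is a map $Q\to T$ whose restriction to $P$ agrees with $v$ in every truncation of $T$. Since $P$ is finite-dimensional, this restriction is homotopic to $v$.

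By Theorem \ref{thm:mcgibbon}, the composition $Q\to T\to\Omega^k(\SO(n)^\wedge_p)$ is nullhomotopic. Thus $v$ lies in the kernel of
\[
[\Sigma^kP,\SO(n)]\longrightarrow[\Sigma^kP,\SO(n)^\wedge_p].
\]
This map is bijective, because $p$-completion does not change mod $p$ homotopy groups. So $v$ is nullhomotopic, which contradicts the nontriviality of $\xi$.
\end{proof}

\section{Derivatives of diffeomorphisms and long knots}
In this section we deloop the derivative map and realise test bundles as derivatives of families of embeddings.

\subsection{Delooping the derivative}\label{sec:derivative}
Fix $m\ge1$ and $c\ge0$, and set $n=m+c$. A configuration of little $m$-discs is a tuple of maps $e_j\colon\bfR^m\to\bfR^m$, each a scaling by some $\lambda_j>0$ followed by a translation, that send the interior of $D^m$ to disjoint subsets of itself. It acts on $\EC(m,c)$ by
\[
(f_1,\ldots,f_k)\longmapsto\prod_j(e_j\times\mathrm{id})\circ f_j\circ(e_j\times\mathrm{id})^{-1}.
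\]
Factors with different indices commute, so this operation is a monoid homomorphism. Hence $\EC(m,c)$ is an $E_m$-algebra in monoids, and thus an $E_{m+1}$-algebra. This is the structure meant in Theorem \ref{thm:C}. For $c=0$, the induced $E_m$-structure on the classifying space is the one meant in Theorem \ref{thm:A}. We write
\[
\delta\colon\EC(m,c)\longrightarrow\Omega^m\GL_n(\bfR)\simeq\Omega^{m+1}\BO(n)
\]
for the map that takes the derivative along $D^m\times\{0\}$.

\begin{lem}\label{lem:deloop}
The map $\delta$ lifts to a map of $E_{m+1}$-algebras. Consequently, its adjoint $\Sigma^{m+1}\EC(m,c)\to\BO(n)$ factors through $B^{m+1}\EC(m,c)$.
\end{lem}

\begin{proof}
Let $\Bun$ be the monoid of fibrewise invertible bundle maps from $T(D^m\times D^c)$ to itself that cover any continuous map and are the identity over $\partial D^m\times D^c$. Conjugation by the derivatives of the $e_j\times\mathrm{id}$ makes it an $E_m$-algebra in monoids, and differentiation $\EC(m,c)\to\Bun$ is a map of such.

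Consider the subalgebra $H=\Omega^m\GL_n(\bfR)\subseteq\Bun$ of bundle maps that cover the identity and do not depend on the $D^c$-coordinate. The underlying self-maps of $D^m\times D^c$ form a convex set and $D^c$ is contractible, so this inclusion is an equivalence. A homotopy inverse is given by restricting the matrix part of a bundle map to $D^m\times\{0\}$. This lifts $\delta$ to an $E_{m+1}$-map with target $H$.

The $E_m$-structure on $H$ differs from the usual one on an $m$-fold loop space only in that the $j$th input is conjugated by the matrix $\mathrm{diag}(\lambda_jI_m,I_c)$. Replacing $\lambda_j$ by $\lambda_j^s$ for $s\in[0,1]$ gives a family of $E_m$-structures on the monoid $H$. Give the monoid of paths $[0,1]\to H$ the structure that uses the parameter $s$ at time $s$. Evaluation at the two ends then identifies $H$ with $\Omega^m\GL_n(\bfR)$ in its usual structure, which is the $E_{m+1}$-algebra $\Omega^{m+1}\BO(n)$. The second claim follows by adjunction.
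\end{proof}

\subsection{Milnor's bundle in rank six}
We rely on the following results from smoothing theory.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Morlet's theorem in its piecewise linear form: the derivative fits into a fibre sequence $\Diff_\partial(D^d)\to\Omega^d\oO(d)\to\Omega^d\PL(d)$; see \cite[Theorem 4.4]{BL}.
\item\label{S2} The map $\pi_7(\PL(6)/\oO(6))\to\pi_7(\PL/\oO)\cong\Theta_7\cong\bfZ/28$ is an isomorphism. Under \ref{S1} this is the isomorphism $\pi_0\Diff_\partial(D^6)\cong\Theta_7$ given by Cerf's theorem \cite{Cerf}; see \cite[Section 2]{CS} for the compatibility and \cite{KM} for the order.
\end{enumerate}

\begin{lem}\label{lem:milnor}
For $d\ge6$ there is a test bundle $P^8(7)\to\BO(d)$ that factors through the map $\PL(d)/\oO(d)\to\BO(d)$.
\end{lem}

\begin{proof}
By stabilising, we may assume $d=6$. Using \ref{S2}, we choose an element of order $7$ in $\pi_7(\PL(6)/\oO(6))$ and extend it to a map $P^8(7)\to\PL(6)/\oO(6)$. Let $\xi$ be the composition of this map with $\PL(6)/\oO(6)\to\BO(6)$.

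If $\xi$ were stably trivial, then $P^8(7)\to\PL/\oO$ would lift to $\PL$. By \ref{S2}, the restriction of such a lift to $S^7$ would have order $7$ in $\pi_7(\PL)$. There is no such element, as one sees from the exact sequence
\[
\pi_8(\oG)\longrightarrow\pi_8(\oG/\PL)\longrightarrow\pi_7(\PL)\longrightarrow\pi_7(\oG),
\]
in which $\pi_8(\oG)$ is finite, $\pi_8(\oG/\PL)\cong\bfZ$, and $\pi_7(\oG)\cong\bfZ/240$ (see \cite{MM}).

So $\xi$ is stably nontrivial. The reduced real $K$-group of $P^8(7)$ has order $7$, and complexification followed by realification is multiplication by $2$. Hence $\xi\otimes\bfC$ is stably nontrivial too. As $a=4=(7+1)/2$, the map $\xi$ is a test bundle.
\end{proof}

\subsection{Realising test bundles}
\begin{prop}\label{prop:families}
Assume $m\ge6$ or $c\ge3$. There are an odd prime $p$ and, for arbitrarily large $l$, maps $u\colon P^l(p)\to\EC(m,c)$ such that the adjoint $\Sigma^{m+1}P^l(p)\to\BO(m+c)$ of $\delta\circ u$ is a test bundle.
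\end{prop}

\begin{proof}
Suppose first that $m\ge6$. Any sufficiently high iterate of the test bundle of Lemma \ref{lem:milnor} for $d=m$ has an adjoint $P^l(7)\to\Omega^m\oO(m)$. This becomes nullhomotopic in $\Omega^m\PL(m)$, since the iterate factors through $\PL(m)/\oO(m)$. By \ref{S1} it therefore lifts to $\Diff_\partial(D^m)\simeq\EC(m,0)$. Taking the product with the identity of $D^c$ gives a map to $\EC(m,c)$, and adds a trivial summand to the bundle.

Now suppose that $c\ge3$. Any sufficiently high iterate of the test bundle of Example \ref{ex:so3} has an adjoint $P^l(3)\to\Omega^m\SO(3)$. We model the target by the smooth maps $g\colon\bfR^m\to\SO(3)\subseteq\SO(c)$ with value $1$ outside $D^m$. Sending $g$ to the embedding $(x,y)\mapsto(x,g(x)y)$ gives a map to $\EC(m,c)$. The derivative of this embedding at $(x,0)$ is $\mathrm{diag}(I_m,g(x))$, so the resulting bundle is the chosen iterate with trivial summands added.
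\end{proof}

\section{Proofs of the main results}
It remains to combine the obstructions of Section 2 with the families of Section 3.

\subsection{Proof of Theorem \ref{thm:C}}
By Proposition \ref{prop:families} and Lemma \ref{lem:deloop}, there is a test bundle that factors through the connected space $B^{m+1}\EC(m,c)$. By Corollary \ref{cor:hspace} this space is not an $H$-space, so the $E_{m+1}$-structure does not extend (see Section \ref{sec:loops}).\qed

\subsection{Proof of Theorem \ref{thm:A}}
An extension as in (i) would make $B^d\BDiff_\partial(D^d)\simeq B^{d+1}\EC(d,0)$ an $H$-space, which we have just excluded.

For (ii), note that the loop space of an $N$-fold loop space is again one. We may therefore loop once and assume that the space $Z$ in question is $\Omega^j\Diff_\partial(D^d)$ for some $j\ge0$, or a connective cover of it. Choose a map $u$ as in Proposition \ref{prop:families} for $(m,c)=(d,0)$, with $l$ so large that $l-j\ge3$ and the adjoint $P^{l-j}(p)\to\Omega^j\Diff_\partial(D^d)$ lifts to $Z$. The composition
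\[
P^{l-j}(p)\longrightarrow Z\longrightarrow\Omega^j\Diff_\partial(D^d)\xrightarrow{\Omega^j\delta}\Omega^{d+j}\SO(d)
\]
is adjoint to a test bundle. Let $N$ be the integer that Proposition \ref{prop:loops} associates to it. If $Z$ were equivalent to an $N$-fold loop space, then we could translate in that loop space to make the equivalence based, and obtain a factorisation that the proposition rules out.\qed

\subsection{Proof of Theorem \ref{thm:B}}
There is a map $\PL(d)/\oO(d)\to\Top(d)/\oO(d)$ over $\BO(d)$. In both cases Lemma \ref{lem:milnor} thus gives a map $f\colon P^8(7)\to X$ whose composition with $X\to\BO(d)$ is a test bundle. Every sufficiently high iterate of this test bundle factors through any given connective cover of $X$, so (i) follows from Corollary \ref{cor:hspace}.

For (ii), set $r=\lfloor d/4\rfloor+1$, so that $4r>d$ and $8r\le2d+8\le n+1$. Consider the map $\bigvee_rP^8(7)\to X$ given by $f$ on each summand. If $\tau_{\le n}X$ is an $H$-space, then the composition of this map with $X\to\tau_{\le n}X$ extends to $P^8(7)^{\times r}$. This product has dimension $8r$ and $X\to\tau_{\le n}X$ is $(n+1)$-connected, so the extension lifts to $X$ relative to the wedge. We obtain a vector bundle of rank $d$ over $P^8(7)^{\times r}$ whose complexification is stably nontrivial on each factor. Theorem \ref{thm:rank} for $p=7$ gives $d\ge4r$, a contradiction.\qed

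\end{document}
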